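\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bH}{\mathbf{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}

\title[Twisted Selmer Groups]{Auxiliary Primes, Jannsen's Conjecture and the Vanishing of Twisted Selmer Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field, $p$ any prime, and $V$ an absolutely irreducible, finitely ramified $p$-adic representation of the absolute Galois group of $F$, equipped with arbitrary local conditions. Global duality bounds from below the dimension of the Selmer group of a twist of $V$. We show that, for every large $j$, infinitely many characters of order $p^j$ attain this bound. Nothing is assumed about the residual representation, the size of the Galois image, or automorphy. In particular, if $V$ is de Rham and self-dual, then infinitely many of its twists have trivial Bloch--Kato Selmer group. We also show that every finitely ramified $p$-adic representation has infinitely many twists with vanishing $H^2$, and that Gross's conjecture on trivial zeros holds for infinitely many twists of any totally odd character, with the number of trivial zeros preserved.
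\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with absolute Galois group $G_F$, let $p$ be a prime, and let $E$ be a finite extension of $\Q_p$. Fix a finite set $S$ of places of $F$ containing those above $p$ and $\infty$, and write $G_S$ for the Galois group of the maximal extension of $F$ unramified outside $S$. A \emph{representation} is a finite-dimensional $E$-vector space $V$ with a continuous action of $G_S$. Its dual is $V^*=\Hom_E(V,E(1))$.

A \emph{Selmer structure} $L$ on $V$ is a choice of subspaces $L_v\subseteq H^1(F_v,V)$ for $v\in S$. Their annihilators under local duality form a Selmer structure $L^{\perp}$ on $V^*$. Put
\[ \delta(V,L)=\sum_{v\in S}\big(\dim L_v-\dim H^0(F_v,V)\big). \]
A character $\chi$ of $G_F$ of finite order is \emph{split at $S$} if it is trivial on the decomposition group of every place of $S$. For such a character, let $V(\chi)$ be the twist, with scalars extended to $E(\chi)$, and let $S_\chi$ be the union of $S$ and the primes where $\chi$ ramifies. The Selmer group $H^1_L(F,V(\chi))$ consists of the classes in $H^1(G_{S_\chi},V(\chi))$ that lie in $L_v\otimes E(\chi)$ at every $v\in S$. If $S_\chi\neq S$, global duality gives
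\begin{equation}\label{wiles}
\dim H^1_L(F,V(\chi))-\dim H^1_{L^\perp}(F,V^*(\chi^{-1}))=\delta(V,L).
\end{equation}
So the Selmer group has dimension at least $\max(\delta(V,L),0)$.

The problem we address is whether this bound is ever attained. For the Bloch--Kato conditions \cite{BK} on a self-dual motive, this is the algebraic form of the question whether some twist of an $L$-function is non-zero at its centre. The model result is due to Kato \cite{Kato} and Rohrlich \cite{Rohrlich}.

\begin{thm}\label{kato}
Let $V$ be the rational $p$-adic Tate module of an elliptic curve over $\Q$. Then $H^1_f(\Q,V(\chi))=0$ for all but finitely many $\chi$ of $p$-power conductor.
\end{thm}

The proof needs both an Euler system and a non-vanishing theorem for $L$-values, and neither is available in general. For cusp forms on $\mathrm{GL}_n$ over $\Q$, non-vanishing twists were found by Luo \cite{Luo} for $n=3$ and by Radziwi\l\l\ and Yang \cite{RY} for $n=4$. Mazur and Rubin \cite{MRDS} obtained vanishing Selmer groups without $L$-functions, for simple abelian varieties whose endomorphisms are all defined over $F$ and for a positive density of primes $p$. Their argument needs an irreducible residual representation and Galois elements with prescribed fixed spaces. Smith \cite{Smith} determined the distribution of Selmer groups in families of twists of order $p$, also under hypotheses on the residual module.

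We solve the existence problem with no hypothesis of this kind.

\begin{thm}\label{main}
Let $V_1,\dots,V_r$ be absolutely irreducible representations with Selmer structures $L_1,\dots,L_r$. There are integers $j_0$ and $k$ such that, for every $j\ge j_0$, there are infinitely many characters $\chi$ of $G_F$ of order $p^j$, split at $S$ and ramified at exactly $k$ primes, with
\[ \dim H^1_{L_i}(F,V_i(\chi^a))=\max\big(\delta(V_i,L_i),0\big) \]
for all $i$ and all $a$ prime to $p$.
\end{thm}

The prime $p=2$ is allowed, and the $V_i$ need not come from geometry. We draw three consequences. The first concerns the Bloch--Kato conditions.

\begin{thm}\label{bk}
Let $V$ be absolutely irreducible and de Rham at the places above $p$, and put
\[ d(V)=\sum_{v\mid p}\dim_E \big(D_{\mathrm{dR},v}(V)/\Fil^0\big)-\sum_{v\mid\infty}\dim_E H^0(F_v,V). \]
For every large $j$ there are infinitely many $\chi$ of order $p^j$, split at $S$, with $\dim H^1_f(F,V(\chi))=\max(d(V),0)$. If $V\simeq V^*$, then these characters satisfy $H^1_f(F,V(\chi))=0$.
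\end{thm}

This applies, for instance, to $(\Sym^{2n-1}V_pA)(1-n)$ for every $n\geq 1$, every $p$, and every elliptic curve $A$ without complex multiplication over any number field.

Jannsen \cite{Jannsen} conjectured that $H^2(G_S,V)=0$ when $V$ is the \'etale cohomology of a smooth projective variety, outside a finite range of Tate twists. Perrin-Riou's weak Leopoldt conjecture \cite{PR} asserts that the corresponding Iwasawa module over the cyclotomic tower is torsion. Both hold after a twist.

\begin{thm}\label{jannsen}
Let $V$ be any representation, not necessarily semisimple. For every large $j$ there are infinitely many characters $\chi$ of $G_F$ of order $p^j$ such that
\[ H^2(G_{S_\chi},V(\chi))=0. \]
For each of them, the weak Leopoldt conjecture holds for $V(\chi)$ over the cyclotomic $\Z_p$-extension of $F$.
\end{thm}

Since the characters of Theorem \ref{main} are split at $p$, twisting by them preserves trivial zeros. Gross \cite{Gross} predicted the exact order of these zeros for $p$-adic $L$-functions of totally real fields. His conjecture is usually approached by $p$-adic transcendence theory, which gives it when there is one trivial zero.

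\begin{thm}\label{gross}
Let $F$ be totally real, let $\eta$ be a totally odd character of $G_F$ of finite order, and let $e$ be the number of places above $p$ at which $\eta$ is locally trivial. For every large $j$ there are infinitely many $\chi$ of order $p^j$, split at the places above $p$ and $\infty$, such that the Gross regulator of $\eta\chi$ is non-zero. For these, $L_p(s,\eta\chi\omega)$ vanishes to order exactly $e$ at $s=0$, where $\omega$ is the Teichm\"uller character.
\end{thm}

Our tool is the one introduced by Thaine \cite{Thaine} and Rubin \cite{Rubin}: cyclic extensions of large $p$-power degree, ramified at completely split primes chosen by Chebotarev's theorem. Such an extension singles out a local condition at each ramified prime, which generalizes the transverse condition of Mazur and Rubin \cite{MRKS}. We let the degree tend to infinity, using the ultraproducts of Scholze \cite{Scholze} as adapted to Selmer groups by Sweeting \cite{Sweeting}. (Kriz and Nordentoft \cite{KN} pass to a related limit on the analytic side.) In the limit, the local condition at a new prime moves in a pencil over $E$ through the unramified condition. The new point is that the member of the pencil can be chosen \emph{after} the prime, and that a generic member lowers the Selmer rank. As this happens in characteristic zero, irreducibility of $V$ is all that is needed.

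\section{Preliminaries}

Let $\cO$ be the ring of integers of $E$ and $\varpi$ a uniformizer. We use local duality, the Poitou--Tate sequence and the Euler characteristic formulas \cite[Chapters VII and VIII]{NSW}. They imply the formula of Greenberg and Wiles,
\begin{equation}\label{gw}
\dim H^1_L(F,V)-\dim H^1_{L^\perp}(F,V^*)=\dim V^{G_F}-\dim (V^*)^{G_F}+\delta(V,L).
\end{equation}
If $\chi$ ramifies at a prime $\lambda\notin S$, then inertia acts on $V(\chi)$ by non-trivial scalars, and so
\begin{equation}\label{acyclic}
H^i(F_\lambda,V(\chi))=0\qquad\text{for all } i.
\end{equation}
Thus \eqref{gw} implies \eqref{wiles}. We may always enlarge $S$, taking $L_v$ to be the unramified subspace at each new place. This changes neither the Selmer groups nor $\delta$.

\begin{lemma}\label{character}
Let $S'\supseteq S$ be a finite set of places such that the ring $\cO_{F,S'}$ of $S'$-integers has class number one. Suppose $\lambda\notin S'$ splits completely in $F\big(\mu_{p^m},(\cO_{F,S'}^\times)^{1/p^m}\big)$. Then there is a homomorphism $G_F\to\Z/p^m$ which is unramified outside $\lambda$, split at $S'$, and surjective on the inertia group at $\lambda$.
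\end{lemma}
\begin{proof}
By class field theory, the maximal abelian extension of conductor dividing $\lambda$ in which $S'$ splits has Galois group $(\cO_F/\lambda)^\times/\im(\cO_{F,S'}^\times)$, and is totally ramified at $\lambda$. This group is cyclic, and its order is divisible by $p^m$ by hypothesis.
\end{proof}

\begin{lemma}\label{pencil}
Let $\alpha,\beta:R\to V$ be linear maps of finite-dimensional $E$-spaces. For all but finitely many $\epsilon\in E$ we have $\dim\ker(\beta-\epsilon\alpha)\le\dim\ker\beta$. If $\alpha(\ker\beta)\not\subseteq\im\beta$, the same is true with strict inequality.
\end{lemma}
\begin{proof}
Choose bases in which $\beta=\left(\begin{smallmatrix}1_s&0\\0&0\end{smallmatrix}\right)$. The upper left $s\times s$ minor of $\beta-\epsilon\alpha$ is a polynomial in $\epsilon$ with constant term $1$. If $\alpha(\ker\beta)\not\subseteq\im\beta$, then $\alpha$ has an entry $u\ne0$ in the lower right block. Adjoining its row and column gives a minor of size $s+1$ equal to $-u\epsilon+O(\epsilon^2)$.
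\end{proof}

For the rest of this section, fix representations $V_1,\dots,V_r$ with stable lattices $T_i$. Fix also a non-principal ultrafilter $\cU$ on the positive integers. The phrase \emph{almost all $n$} means all $n$ in some member of $\cU$, and $\prod_{\cU}$ denotes the ultraproduct. We put
\begin{align*}
F_m&=\text{the field cut out by $\mu_{p^m}$ and all the $T_i/p^m$},\\
\cG&=\text{the group of all sequences $(g_n)$ in $G_F$}.
\end{align*}
Since $G_F$ is compact, the limit along $\cU$ is a homomorphism $\cG\to G_F$. We let $\cG$ act on Galois modules through it, and we regard $G_F$ as the subgroup of constant sequences. Let $\cN$ be the normal subgroup of $\cG$ that acts trivially on $\mu_{p^\infty}$ and on every $V_i$.

\begin{defin}
An \emph{auxiliary prime} is a sequence $\lambda=(\lambda_n)$ of primes outside $S$ such that, for each $m$, the prime $\lambda_n$ splits completely in $F_m$ for almost all $n$.
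\end{defin}

The norm of $\lambda_n$ then tends to infinity along $\cU$. We fix a decomposition group $D_{\lambda_n}\subset G_F$, a Frobenius element in it, and an inertia element generating the maximal pro-$p$ quotient of inertia. As $n$ varies these give elements $\varphi_\lambda$ and $\sigma_\lambda$ of $\cN$.

Let $\Sigma$ be a finite set of auxiliary primes whose $n$-th terms are distinct for each $n$. Write $\Sigma_n$ for the set of $n$-th terms and $G_n$ for $G_{S\cup\Sigma_n}$. For a finite $p$-primary $G_S$-module $A$ and $i\le2$, put
\[ \bH^i_\Sigma(A)=\prod\nolimits_{\cU}H^i(G_n,A). \]
The order of $H^1(G_n,A)$ is at most $|H^1(G_S,A)|\cdot|A|^{|\Sigma|}$, and the order of $H^2(G_n,A)$ is then bounded by the Euler characteristic formula. So $\bH^i_\Sigma(A)$ is finite. For a representation $V$ with stable lattice $T$ and quotient $W=V/T$, put
\begin{gather*}
\bH^i_\Sigma(T)=\varprojlim_m\bH^i_\Sigma(T/p^m),\qquad \bH^i_\Sigma(V)=\bH^i_\Sigma(T)\otimes_{\cO}E,\\
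\bH^i_\Sigma(W)=\varinjlim_m\bH^i_\Sigma(W[p^m]).
\end{gather*}

The groups of $1$-cocycles $Z^1(G_n,A)$ also have bounded order, so every class in $\bH^1_\Sigma(T)$ comes from an element $(x_{n,m})$ of $\varprojlim_m\prod_{\cU}Z^1(G_n,T/p^m)$. Such an element defines a crossed homomorphism
\[ x:\cG\to T,\qquad x(g)\bmod p^m=\lim\nolimits_{\cU}\,x_{n,m}(g_n), \]
and is determined by it. In this way $\bH^1_\Sigma(V)$ embeds in the cohomology $H^1(\cG,V)$ of the abstract group $\cG$. The restriction of a class to $\cN$ is a well-defined $\cG$-equivariant homomorphism.

Now let $V$ be one of the $V_i$ or $V_i^*$. A class $x\in\bH^1_\Sigma(V)$ has localizations
\[ x_v\in H^1(F_v,V)\quad(v\in S),\qquad x_\lambda=\big(x(\varphi_\lambda),x(\sigma_\lambda)\big)\in V\oplus V\quad(\lambda\in\Sigma), \]
and likewise for $W$. Fixing a basis of $\Z_p(1)$, we write $\langle\ ,\ \rangle:V\times V^*\to E$ for evaluation.

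\begin{proposition}\label{limit}
With this notation, the following hold.
\begin{enumerate}[\upshape(i)]
\item The $\cO$-module $\bH^1_\Sigma(T)$ is finitely generated, and $\bH^1_\Sigma(T)\otimes E/\cO$ is a submodule of finite index in $\bH^1_\Sigma(W)$. The kernel of $\bH^1_\Sigma(W[p^m])\to\bH^1_\Sigma(W)$ is a quotient of $W^{G_F}$.
\item The classes $x\in\bH^1_\Sigma(V)$ with $x(\sigma_\lambda)=0$ form the subspace $\bH^1_{\Sigma\smallsetminus\{\lambda\}}(V)$. Moreover $\bH^1_{\varnothing}(V)=H^1(G_S,V)$.
\item The local pairing at $\lambda\in\Sigma$ is a non-zero multiple of
\[ \langle x(\sigma_\lambda),y(\varphi_\lambda)\rangle-\langle x(\varphi_\lambda),y(\sigma_\lambda)\rangle . \]
Under the sum of the local pairings over $S\cup\Sigma$, the localizations of $\bH^1_\Sigma(V)$ and of $\bH^1_\Sigma(V^*)$ are exact annihilators.
\end{enumerate}
\end{proposition}
\begin{proof}
Ultraproducts, direct limits, and inverse limits of finite groups are exact. So the usual long exact sequences hold in degrees at most $2$. They show that $\bH^i_\Sigma(T)/p$ embeds in the finite group $\bH^i_\Sigma(T/p)$. By Nakayama's lemma for compact modules, $\bH^i_\Sigma(T)$ is finitely generated. They also give the exact sequence
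\[ 0\to\bH^1_\Sigma(T)\otimes E/\cO\to\bH^1_\Sigma(W)\to\bH^2_\Sigma(T)_{\mathrm{tors}}\to0 \]
and the last assertion of (i).

Fix $m$. For almost all $n$, the group $D_{\lambda_n}$ acts trivially on $T/p^m$, and $D_{\lambda_n}^{\mathrm{ab}}/p^m$ is free over $\Z/p^m$ on the two chosen elements. Hence $H^1(F_{\lambda_n},T/p^m)=(T/p^m)^2$, and the unramified classes are those whose second coordinate vanishes. This proves (ii).

For almost all $n$ we also have $\mu_{p^{m+1}}\subset F_{\lambda_n}$. The cup product on $H^1(F_{\lambda_n},\Z/p^m)$ is then perfect and alternating, so it is a unit times the determinant. This gives the formula in (iii). Let $W^*$ be the Cartier dual of $T$, a quotient of $V^*$ by a lattice. By Poitou--Tate duality, the localizations of $H^1(G_n,T/p^m)$ and $H^1(G_n,W^*[p^m])$ at $S\cup\Sigma_n$ are exact annihilators. The same therefore holds for the compact group $\bH^1_\Sigma(T)$ and the discrete group $\bH^1_\Sigma(W^*)$. By (i), the image of $\bH^1_\Sigma(V^*)$ has finite index in $\bH^1_\Sigma(W^*)$, and (iii) follows on inverting $p$.
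\end{proof}

\section{The Vanishing Theorem}

This section contains the proof of Theorem \ref{main}. We first make a modified Selmer group vanish in the limit, and then return to characters of finite order.

\subsection{Hypotheses \& Notation}
Until \S\ref{proofmain} we assume the following.
\begin{itemize}
\item The ring $\cO_{F,S}$ has class number one.
\item Each $V_i$ is irreducible and has a Selmer structure $L_i$ with $\delta(V_i,L_i)\le0$.
\item Some $\tau\in G_F$ fixes $\mu_{p^\infty}$ and acts on each $V_i$ as multiplication by a root of unity $\zeta_i\in E$ with $\zeta_i^2\ne1$.
\end{itemize}
The last condition will be arranged by a preliminary twist. It implies that $V_i$ and $V_i^*$ have no non-zero $G_F$-invariants. When one index $i$ is under discussion we drop it from the notation.

\begin{defin}\label{auxchar}
An \emph{auxiliary character} with support $\Sigma$ is a sequence $\chi=(\chi_n)$ of homomorphisms $\chi_n:G_n\to\Z/p^{m_n}$, split at $S$, where $m_n\to\infty$ along $\cU$. It defines a homomorphism $\chi:\cG\to\Z_p$. We require that $\chi(\sigma_\lambda)\ne0$ for every $\lambda\in\Sigma$, and that $\chi(\sigma_\lambda)=1$ for at least one $\lambda\in\Sigma$.
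\end{defin}

\subsection{The Spaces $\bH_\chi(V)$}
Let $\chi$ be an auxiliary character. Define $\bH_\chi(V)$ to be the space of $x\in\bH^1_\Sigma(V)$ such that $x_v\in L_v$ for $v\in S$ and
\begin{equation}\label{slope}
\chi(\sigma_\lambda)\,x(\varphi_\lambda)=\chi(\varphi_\lambda)\,x(\sigma_\lambda)\qquad\text{for }\lambda\in\Sigma.
\end{equation}
Define $\bH_\chi(V^*)$ in the same way using $L^\perp$. Condition \eqref{slope} says that $x_\lambda=(\chi(\varphi_\lambda)w,\chi(\sigma_\lambda)w)$ for some $w\in V$. By Proposition \ref{limit}(iii), these conditions for $V$ and for $V^*$ are exact annihilators.

\begin{lemma}\label{euler}
We have $\dim\bH_\chi(V)-\dim\bH_\chi(V^*)=\delta(V,L)$.
\end{lemma}
\begin{proof}
Let $R\subseteq\bH^1_\Sigma(V)$ and $R'\subseteq\bH^1_\Sigma(V^*)$ be cut out by the conditions at $S$ alone. Let $P=(V\oplus V)^\Sigma$ and $P'=(V^*\oplus V^*)^\Sigma$. By Proposition \ref{limit}(iii), if $I$ is the image of $R$ in $P$, then the image of $R'$ in $P'$ is $I^\perp$. For a subspace $C\subseteq P$ we have
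\[ \dim(I\cap C)-\dim(I^\perp\cap C^\perp)=\dim I+\dim C-\dim P. \]
Hence $\dim\ker(R\to P/C)-\dim\ker(R'\to P'/C^\perp)$ depends only on $\dim C$. The conditions \eqref{slope} and the conditions $x(\sigma_\lambda)=0$ define subspaces of the same dimension. For the latter, the difference is $\delta(V,L)$, by Proposition \ref{limit}(ii) and \eqref{gw}.
\end{proof}

The next two lemmas produce the prime to be added to $\Sigma$.

\begin{lemma}\label{frobenius}
Let $x\in\bH^1_\Sigma(V)$ and $y\in\bH^1_\Sigma(V^*)$ be non-zero. There is $g\in\cN$ such that
\[ \langle x(g),y(g)\rangle\ne0,\qquad\chi(g)\ne0,\qquad\kappa(g)=0\ \text{ for all }\kappa\in\bH^1_\Sigma(\Z_p(1)). \]
\end{lemma}
\begin{proof}
For every $h\in\cG$, the commutator of $\tau$ and $h$ lies in $\cN$. If $x$ vanished on $\cN$, a cocycle representing it would satisfy $x(\tau h)=x(h\tau)$, that is,
\[ (\zeta-1)x(h)=(h-1)x(\tau). \]
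It would then be a coboundary. So $x(\cN)\ne0$, and by irreducibility $x(\cN)$ spans $V$. Likewise $y(\cN)$ spans $V^*$, on which $\tau$ acts by $\zeta^{-1}$. The biadditive form $B(h,h')=\langle x(h),y(h')\rangle$ on $\cN$ is therefore non-zero. It satisfies
\[ B(\tau h\tau^{-1},h')=\zeta B(h,h'),\qquad B(h',\tau h\tau^{-1})=\zeta^{-1}B(h',h). \]
Since $\zeta\ne\zeta^{-1}$, it is not skew-symmetric. Choose $h\in\cN$ with $B(h,h)\ne0$, and put $g_1=\tau h\tau^{-1}h^{-1}$. Then
\[ B(g_1,g_1)=(\zeta-1)(\zeta^{-1}-1)B(h,h)\ne0. \]
Both $\chi$ and every $\kappa$ vanish at $g_1$, because $\tau$ acts trivially on $\Z_p$ and $\Z_p(1)$.

Next take $\lambda\in\Sigma$, let $q$ be the order of $\zeta$, and put $h_2=\prod_{i=0}^{q-1}\tau^i\sigma_\lambda\tau^{-i}\in\cN$. Then $x(h_2)=0$, $y(h_2)=0$ and $\chi(h_2)=q\chi(\sigma_\lambda)\ne0$. The cyclotomic character has open image, so some $\gamma\in G_F$ acts on $\Z_p(1)$ by an integer $u>1$. Put $g_2=\gamma h_2\gamma^{-1}h_2^{-u}$. Then $x$, $y$ and every $\kappa$ vanish at $g_2$, while $\chi(g_2)=(1-u)\chi(h_2)\neq0$. The element $g=g_1g_2$ has the required properties.
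\end{proof}

\begin{lemma}\label{newprime}
Let $\Sigma$ be given, possibly empty. Let $g\in\cN$ satisfy $\kappa(g)=0$ for all $\kappa\in\bH^1_\Sigma(\Z_p(1))$. Then there are an auxiliary prime $\lambda$ with $\lambda_n\notin\Sigma_n$, and an auxiliary character $\psi$ with support $\{\lambda\}$, such that:
\begin{enumerate}[\upshape(i)]
\item $\psi_n$ is split at $S\cup\Sigma_n$, and $\psi(\sigma_\lambda)=1$, $\psi(\varphi_\lambda)=0$;
\item $z(\varphi_\lambda)=z(g)$ for every $z$ in $\bH^1_\Sigma(V_i)$, $\bH^1_\Sigma(V_i^*)$ or $\bH^1_\Sigma(\Z_p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K_{n,m}$ be obtained from $F_m$ by adjoining the $p^m$-th roots of all $(S\cup\Sigma_n)$-units. Any sequence of such units defines, by Kummer theory, an element of $\bH^1_\Sigma(\Z_p(1))$. So for each $m$, the element $g_n$ fixes $K_{n,m}$ for almost all $n$. Let $m_n$ be the largest $m\le n$ such that $g_n$ fixes $K_{n,m}$. Then $m_n\to\infty$ along $\cU$.

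For each $n$, choose a finite Galois extension $K_n/F$, unramified outside $S\cup\Sigma_n$, which contains $K_{n,m_n}$. Take it so large that every cocycle of $G_n$ with values in $T_i/p^m$, its Cartier dual, or $\Z/p^m$, for $m\le n$, factors through its Galois group. There are only finitely many such cocycles. By Chebotarev's theorem there is a prime $\lambda_n\notin S\cup\Sigma_n$ with a Frobenius element that agrees with $g_n$ on $K_n$. Then $\lambda=(\lambda_n)$ is an auxiliary prime and (ii) holds.

Lemma \ref{character} gives $\psi_n:G_F\to\Z/p^{m_n}$, which we scale to take the value $1$ on the chosen inertia element. Finally, we multiply the Frobenius element by a power of that inertia element so that $\psi_n$ vanishes on it. This does not affect (ii).
\end{proof}

\begin{proposition}\label{vanish}
There is an auxiliary character $\chi$ such that $\bH_\chi(V_i)=0$ for every $i$.
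\end{proposition}
\begin{proof}
Auxiliary characters exist, by Lemma \ref{newprime} with $\Sigma=\varnothing$ and $g=1$. Choose $\chi$, with support $\Sigma$, so that $\sum_i\dim\bH_\chi(V_i)$ is least. Suppose that $V$ is one of the $V_i$ and that $0\ne x\in\bH_\chi(V)$. Since $\delta(V,L)\le0$, Lemma \ref{euler} gives $0\ne y\in\bH_\chi(V^*)$. Take $g$ from Lemma \ref{frobenius}, and then $\lambda$ and $\psi$ from Lemma \ref{newprime}.

For a non-zero integer $a$ put $\chi'=\chi+a\psi$, where the $n$-th terms are added modulo the smaller of their two moduli. This is an auxiliary character with support $\Sigma\cup\{\lambda\}$. It imposes the same conditions as $\chi$ at $\Sigma$, because $\psi$ is split there. At $\lambda$ we have
\[ \chi'(\sigma_\lambda)=a,\qquad\chi'(\varphi_\lambda)=b,\qquad\text{where } b=\chi(g)\ne0. \]
Let $R_i\subseteq\bH^1_{\Sigma\cup\{\lambda\}}(V_i)$ be cut out by the conditions at $S\cup\Sigma$. It does not depend on $a$. Define $\alpha_i,\beta_i:R_i\to V_i$ by $\alpha_i(z)=z(\varphi_\lambda)$ and $\beta_i(z)=z(\sigma_\lambda)$. Then
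\[ \bH_\chi(V_i)=\ker\beta_i,\qquad\bH_{\chi'}(V_i)=\ker\Big(\beta_i-\frac ab\,\alpha_i\Big). \]

Consider the index with $V_i=V$, and pair any $z\in R_i$ with $y$. The local pairings at $S\cup\Sigma$ vanish, so by Proposition \ref{limit}(iii) the pairing at $\lambda$ vanishes too. Since $y(\sigma_\lambda)=0$, this says that $\langle\beta_i(z),y(g)\rangle=0$. On the other hand, $x\in\ker\beta_i$ and
\[ \langle\alpha_i(x),y(g)\rangle=\langle x(g),y(g)\rangle\ne0. \]
Thus $\alpha_i(\ker\beta_i)\not\subseteq\im\beta_i$. By Lemma \ref{pencil}, for all but finitely many $a$, passing from $\chi$ to $\chi'$ lowers the dimension for $V$ and raises it for no other $V_i$. This contradicts the choice of $\chi$.
\end{proof}

\subsection{The Modules $Z_n$}
Fix $\chi$ as in Proposition \ref{vanish}. Let $V$ be one of the $V_i$, put $W=V/T$, and let $L_v(W)$ be the image of $L_v$ in $H^1(F_v,W)$.

\begin{lemma}\label{bounded}
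There is an integer $c\geq1$ with the following property. For every $m$ and almost all $n$, the number $p^c$ kills every class $\xi\in H^1(G_n,W[p^m])$ such that
\begin{enumerate}[\upshape(a)]
\item the image of $\xi$ in $H^1(F_v,W)$ lies in $L_v(W)$ for all $v\in S$;
\item for each $\lambda\in\Sigma$, the restriction of $\xi$ to $D_{\lambda_n}$ is $g\mapsto\chi_n(g)b_\lambda$ for some $b_\lambda\in W[p^m]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bH_\chi(W)\subseteq\bH^1_\Sigma(W)$ be cut out by the images of the local conditions that define $\bH_\chi(V)$. The functor $X\mapsto\Hom_{\cO}(E,X)$ is exact on cofinitely generated torsion $\cO$-modules. By Proposition \ref{limit}(i), it carries $\bH^1_\Sigma(W)$ to $\bH^1_\Sigma(V)$. It likewise carries each local group and local condition for $W$ to the one for $V$. So it carries $\bH_\chi(W)$ to $\bH_\chi(V)=0$, and $\bH_\chi(W)$ is finite.

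The ultraproduct of the groups defined by (a) and (b) maps into $\bH_\chi(W)$, with kernel of order at most $|W^{G_F}|<\infty$. Its order is therefore bounded independently of $m$.
\end{proof}

We enlarge $c$ so that $\chi(\sigma_\lambda)$ divides $p^c$ for all $\lambda\in\Sigma$. Put
\[ \Lambda_n=\cO[t]/\big((1+t)^{p^{m_n}}-1\big),\qquad M_n=\Hom_{\cO}(\Lambda_n,W). \]
We let $g\in G_n$ act on the $\Lambda_n$-module $M_n$ by its action on $W$ followed by multiplication by $(1+t)^{\chi_n(g)}$. Since $\chi_n$ is split at $S$, we have $H^1(F_v,M_n)=\Hom_{\cO}(\Lambda_n,H^1(F_v,W))$ for $v\in S$.

Consider the pairs $(\xi,(w_\lambda)_{\lambda\in\Sigma})$, with $\xi\in Z^1(G_n,M_n)$ and $w_\lambda\in M_n$, such that
\begin{itemize}
\item the class of $\xi$ at each $v\in S$ lies in $\Hom_{\cO}(\Lambda_n,L_v(W))$;
\item $\xi(g)=(g-1)w_\lambda$ for all $\lambda\in\Sigma$ and $g\in D_{\lambda_n}$.
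\end{itemize}
Each $w\in M_n$ gives a \emph{trivial} pair, with $\xi(g)=(g-1)w$ and $w_\lambda=w$ for all $\lambda$. Let $Z_n$ be the $\Lambda_n$-module of pairs modulo trivial pairs.

Fix $\lambda^0\in\Sigma$. Every element of $Z_n$ has a unique \emph{normalized} representative, namely the one with $w_{\lambda^0}=0$. If the element is killed by an ideal $J$ of $\Lambda_n$, then this representative takes its values in $M_n[J]$.

\begin{lemma}\label{annihilator}
For almost all $n$ there is a polynomial $f_n\in\cO[t]$ annihilating $Z_n$, such that the coefficientwise limit $f=\lim_{\cU}f_n\in\cO[[t]]$ is non-zero.
\end{lemma}
\begin{proof}
We first show that, for each $m>c$ and almost all $n$,
\begin{equation}\label{firstorder}
p^{3c}\,t\cdot Z_n[p^m,t^2]=0.
\end{equation}
We may assume that $m_n\ge m$ and that every $D_{\lambda_n}$ acts trivially on $W[p^m]$. Evaluation at $1$ and $t$ identifies $M_n[p^m,t^2]$ with $W[p^m]\oplus W[p^m]$, in such a way that
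\[ t(a,b)=(b,0),\qquad g(a,b)=(ga+\chi_n(g)gb,\ gb). \]
Represent $z\in Z_n[p^m,t^2]$ by a pair with $\xi=(\xi_1,\xi_2)$ and $w_\lambda=(a_\lambda,b_\lambda)$. Then $\xi_2$ is a cocycle, both components satisfy condition (a) of Lemma \ref{bounded}, and on $D_{\lambda_n}$ we have
\begin{equation}\label{components}
\xi_2=0,\qquad\xi_1=\chi_n\cdot b_\lambda.
\end{equation}
By Lemma \ref{bounded}, $p^c\xi_2$ is a coboundary. So $p^cz$ has a representative with values in $M_n[p^m,t^2]$ and with $\xi_2=0$. For this representative $\xi_1$ is a cocycle, and \eqref{components} shows that Lemma \ref{bounded} applies to it. So $p^{2c}z$ has a representative with $\xi=0$. For that representative, \eqref{components} evaluated on inertia gives $p^cb_\lambda=0$ for all $\lambda$. Hence it is killed by $p^ct$, which proves \eqref{firstorder}.

Let $X_n$ be the Pontryagin dual of $Z_n$. The space $Z_n[\varpi,t]$ embeds in $Z^1(G_n,W[\varpi])\times W[\varpi]^\Sigma$, so its dimension over $\cO/\varpi$ is at most some integer $s\ge1$ independent of $n$. By Nakayama's lemma, $X_n$ is generated by $s$ elements over $\Lambda_n$. Take $m=3cs+1$. The dual of \eqref{firstorder} reads
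\[ p^{3c}tX_n\subseteq t^2X_n+p^mX_n. \]
Writing this out on the generators, we find $s\times s$ matrices $A_n,B_n$ over $\cO[t]$ such that
\[ f_n=\det\big(p^{3c}t\cdot1_s-t^2A_n-p^mB_n\big) \]
annihilates $X_n$, and hence $Z_n$. The coefficient of $t^s$ in $f_n$ is congruent to $p^{3cs}$ modulo $p^{3cs+1}$. The same is true of $f$, so $f\neq0$.
\end{proof}

\begin{proposition}\label{descent}
There is an integer $j_0$ with the following property. For each $j\ge j_0$, for almost all $n$, and for every primitive $p^j$-th root of unity $\theta$, the character $\psi(g)=\theta^{\chi_n(g)}$ has order $p^j$, is ramified exactly at $\Sigma_n$, and satisfies $H^1_L(F,V(\psi))=0$.
\end{proposition}
\begin{proof}
By Weierstrass preparation, $f$ has finitely many zeros in the open unit disc. Choose $j_0>c$ such that $f(\theta-1)\ne0$ whenever $\theta$ has order $p^j$ with $j\ge j_0$. Fix such a $j$. For almost all $n$ we have $m_n\ge j$, and $f_n(\theta-1)\ne0$ for each $\theta$ of order $p^j$, by continuity. The assertions on the order and ramification of $\psi$ follow from Definition \ref{auxchar} and the inequality $j>c$.

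Let $\Phi$ be the $p^j$-th cyclotomic polynomial evaluated at $1+t$. It is coprime to $f_n$ in $E[t]$. So the module $Z_n[\Phi]$, which is killed by both, has finite exponent.

Let $U=\Hom_{\cO}(\Lambda_n/\Phi,V)$, with $G_n$ acting by the same rule as on $M_n$, and with local conditions $\Hom_{\cO}(\Lambda_n/\Phi,L_v)$. After extension of scalars, $U$ is the direct sum of the $V(\psi)$ as $\theta$ varies. It therefore suffices to show that the Selmer group of $U$ is zero.

Let $\xi$ be a cocycle representing an element of that group. By \eqref{acyclic}, there are $w_\lambda\in U$ with $\xi(g)=(g-1)w_\lambda$ on $D_{\lambda_n}$. Changing $\xi$ by a coboundary, we arrange that $w_{\lambda^0}=0$. For every $l\ge0$, the image of $p^{-l}(\xi,(w_\lambda))$ under the natural map $U\to M_n$ is the normalized representative of an element of $Z_n[\Phi]$. The kernel of $U\to M_n$ is a lattice. So if $\xi\ne0$, these elements have unbounded order, which is impossible. Hence $\xi=0$.
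\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
We now drop the standing hypotheses. Enlarge $S$ so that $\cO_{F,S}$ has class number one, and $E$ so that it contains $\mu_{p^2}$. By Lemma \ref{character} and Chebotarev's theorem, there is a character $\chi_0$ of order $p^2$, split at $S$, which is totally ramified at one prime $\mathfrak q\notin S$ and unramified elsewhere.

Put $(U_i,L_i')=(V_i,L_i)$ if $\delta(V_i,L_i)\le0$, and $(U_i,L_i')=(V_i^*,L_i^\perp)$ otherwise. By \eqref{gw}, passing to the dual changes the sign of $\delta$, so $\delta(U_i,L_i')\le0$ in both cases. Consider the finitely many representations
\[ U_i(\chi_0^a),\qquad 1\le i\le r,\quad a\in(\Z/p^2)^\times, \]
of $G_{S\cup\{\mathfrak q\}}$, with the conditions $L_i'$ at $S$. By \eqref{acyclic}, the prime $\mathfrak q$ imposes no condition and contributes nothing to $\delta$. Let $\tau$ be an inertia element at $\mathfrak q$ such that $\chi_0(\tau)$ has order $p^2$. It fixes $\mu_{p^\infty}$ and acts on $U_i(\chi_0^a)$ by the scalar $\chi_0(\tau)^a$, whose square is not $1$. So this list satisfies the standing hypotheses.

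Apply Proposition \ref{vanish} to the list, and Proposition \ref{descent} to each of its members. For every large $j$ and almost all $n$, we obtain a character $\psi$ of order $p^j$, split at $S\cup\{\mathfrak q\}$ and ramified exactly at $\Sigma_n$, such that
\[ H^1_{L_i'}\big(F,U_i(\chi_0^a\psi^b)\big)=0\qquad\text{for all $i$ and all $a,b$ prime to $p$.} \]
For $j>2$, the character $\chi=\chi_0\psi$ has order $p^j$, is split at $S$, and ramifies at $k=|\Sigma|+1$ primes. If $\delta(V_i,L_i)\le0$, we have shown that $H^1_{L_i}(F,V_i(\chi^a))=0$. Otherwise we have shown that $H^1_{L_i^\perp}(F,V_i^*(\chi^{-a}))=0$, and \eqref{wiles} gives the stated dimension. Finally, the norms of the primes in $\Sigma_n$ tend to infinity along $\cU$, so infinitely many distinct characters occur. This proves Theorem \ref{main}. \qed

\section{The Conjectures of Bloch--Kato, Jannsen and Gross}

Each of the remaining theorems comes from a choice of local conditions.

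\begin{proof}[Proof of Theorem \ref{bk}]
Take $L_v=H^1_f(F_v,V)$ at the finite places of $S$. The difference $\dim L_v-\dim H^0(F_v,V)$ is zero for $v\nmid p$, and is $\dim_E(D_{\mathrm{dR},v}(V)/\Fil^0)$ for $v\mid p$. Moreover $L_v^\perp=H^1_f(F_v,V^*)$. These facts are in \cite[Proposition 3.8 and Corollary 3.8.4]{BK}. Thus $\delta(V,L)=d(V)$. For $\chi$ split at $S$ we have $H^1_L(F,V(\chi))=H^1_f(F,V(\chi))$, by \eqref{acyclic}. So Theorem \ref{main} gives the first assertion. If $V\simeq V^*$, then \eqref{gw} gives $d(V)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jannsen}]
Enlarge $E$ so that the Jordan--H\"older factors $V_1,\dots,V_r$ of $V$ are absolutely irreducible. Every finite place is finitely decomposed in the cyclotomic $\Z_p$-extension of $F$. So all but finitely many finite-order characters $\varepsilon$ of that extension satisfy $H^0(F_v,V_i(\varepsilon)^*)=0$ for all $i$ and all finite $v\in S$. Fix such an $\varepsilon$ and adjoin its values to $E$. By local duality, $H^2(F_v,V_i(\varepsilon))=0$ for $v\in S$.

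Give $V_i(\varepsilon)$ the local conditions $L_v=H^1(F_v,V_i(\varepsilon))$. By the local Euler characteristic formula,
\[ \delta(V_i(\varepsilon),L)=[F:\Q]\dim V_i-\sum_{v\mid\infty}\dim H^0(F_v,V_i)\ge0. \]
Let $\chi'$ be a character given by Theorem \ref{main} for this list, of order $p^j$ greater than that of $\varepsilon$, and put $\chi=\varepsilon\chi'$. By \eqref{wiles}, the group $H^1(G_{S_\chi},V_i(\chi)^*)$ contains no non-zero class that is locally trivial on $S_\chi$. By Poitou--Tate duality, $H^2(G_{S_\chi},V_i(\chi))$ therefore embeds in the sum of the local groups $H^2(F_v,V_i(\chi))$ for $v\in S_\chi$. These are zero by the choice of $\varepsilon$ and by \eqref{acyclic}. Induction along a composition series gives $H^2(G_{S_\chi},V(\chi))=0$.

Finally, let $T$ be a stable lattice in $V(\chi)$. The second Iwasawa cohomology group of $T$ over the cyclotomic $\Z_p$-extension is a finitely generated Iwasawa module. Its coinvariants embed in the finite group $H^2(G_{S_\chi},T)$, so it is a torsion module.
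\end{proof}

\begin{proof}[Proof of Theorem \ref{gross}]
Let $V=E(1)(\eta)$, and let $S$ contain the primes where $\eta$ ramifies. Take the unramified condition at finite $v\nmid p$. Take $L_v=H^1(F_v,V)$ at the places above $p$ where $\eta$ is locally non-trivial. At the other $e$ places above $p$, Kummer theory identifies $H^1(F_v,V)$ with $F_v^\times\widehat\otimes E$, and we let $L_v$ be the kernel of $\log_p\circ N_{F_v/\Q_p}$.

In both cases $\dim L_v=[F_v:\Q_p]$ and $H^0(F_v,V)=0$. Every complex conjugation acts trivially on $V$. Hence $\delta(V,L)=0$, and Theorem \ref{main} supplies characters $\chi$ with $H^1_L(F,V(\chi))=0$.

Let $H$ be the field cut out by $\eta\chi$. By Kummer theory and the finiteness of the class group, $H^1_L(F,V(\chi))$ is the subspace of
\[ \big(\cO_H[1/p]^\times\otimes E(\chi)\big)^{(\eta\chi)^{-1}} \]
on which the $e$ local maps $\log_p\circ N$ vanish. This space of $p$-units has dimension $e$, and the Gross regulator is the determinant of those $e$ maps, up to a non-zero normalizing factor. So the regulator is non-zero.

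By the Gross--Stark formula, proved by Dasgupta, Kakde and Ventullo \cite{DKV}, the function $L_p(s,\eta\chi\omega)$ vanishes to order at least $e$ at $s=0$, and its $e$-th derivative there is a non-zero multiple of the regulator. This gives the last assertion.
\end{proof}

\begin{remark}
Some restriction on the order of $\chi$ is necessary in Theorem \ref{main}. Take an elliptic curve over $\Q$ with root number $-1$, and let $S$ contain its bad primes. Every quadratic twist split at $S$ again has root number $-1$, and hence has odd Selmer rank by the $p$-parity theorem \cite{DD}. In our proof this obstruction is removed by the condition $\zeta\ne\zeta^{-1}$ in Lemma \ref{frobenius}. Irreducibility is also necessary, as one sees from a direct sum of two representations whose invariants $\delta$ have opposite signs.
\end{remark}

\begin{remark}
These are existence theorems. The proof gives no bound for $j_0$ and no density for the characters. It says nothing about the conjectures of Jannsen, Perrin-Riou and Gross for the untwisted representation. The non-vanishing of the complex $L$-values predicted by Theorem \ref{bk} and the Bloch--Kato conjecture is not proved here.
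\end{remark}

\end{document}
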